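# Explicit bounds for Iitaka fibrations in every Kodaira dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viehweg and Zhang proved that the Iitaka fibration of a variety of Kodaira dimension 2 is defined by a pluricanonical system of computable degree, depending on two invariants of the fibre. Birkar and Zhang extended this to every Kodaira dimension, with a non-explicit constant. We give a closed formula for such a degree in every Kodaira dimension. It is polynomial in the Fujino–Mori denominator and independent of the dimension of the variety. In particular, $|mK_X|$ is birational for every $n$-fold of general type once $m\ge 2^{3\cdot 8^n(n!)^3}$.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a smooth projective $n$-fold of Kodaira dimension $\kappa\ge1$, and let $F$ be a very general fibre of its Iitaka fibration. Let $b$ be the least positive integer with $|bK_F|\neq\emptyset$. Let $\beta$ be the middle Betti number of a smooth model of the associated cyclic cover of $F$, and put
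$$N(\beta)=\operatorname{lcm}\{m:\varphi(m)\le\beta\}.$$

**Previous results.**

* For $\kappa=n$, Hacon–McKernan, Takayama and Tsuji [HM, Ta, Ts] proved that there is an $r_n$ such that $|mK_X|$ is birational for all $m\ge r_n$. One has $r_2=5$ (Bombieri) and $r_3\le57$ [CC, Ch]. For $n\ge4$, I know of explicit bounds only under extra hypotheses, as in [CEW].
* Fujino–Mori [FM] for $\kappa=1$, and Viehweg–Zhang [VZ] for $\kappa=2$, found a computable $m(b,\beta)$ such that $|mK_X|$ defines the Iitaka fibration.
* Birkar–Zhang [BZ] proved that such an $m(n,b,\beta)$ exists for every $\kappa$. Their proof uses the ACC and DCC theorems of [HMX2] and gives no value for $m$.
* OpenAI has recently announced a proof that a degree depending only on $n$ exists. This is reported in [LW, §1.1], which describes explicit bounds as the remaining problem. I have not examined that work and do not use it.

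**New results.** Put
$$c_d=3\cdot 8^d\,(d!)^3 .$$

**Theorem A.** *Let $p=bN(\beta)$. Then $|mK_X|$ defines the Iitaka fibration for every multiple $m$ of $p$ with $m\ge p^{c_\kappa}$.*

For $\kappa=2$, the constant of [VZ] can therefore be taken to be $(bN(\beta))^{1536}$. To my knowledge, Theorem A gives the first explicit bound valid for arbitrary $\kappa$. It does not remove the dependence on $b$ and $\beta$, and it does not improve the small constants known for $n\le 3$.

Theorem A follows from an explicit form of the Birkar–Zhang birationality theorem for the coefficient set
$$\Phi_p=\Big\{1-\frac{v}{pu}\ :\ u,v\in\mathbb Z,\ u\ge1,\ 0\le v\le p\Big\}.$$

**Theorem B.** *Let $p\ge2$ be an integer and $X$ a smooth projective variety of dimension $d\geq 1$. Let $B$ be a divisor with simple normal crossing (snc) support and coefficients in $\Phi_p$, and let $M$ be a nef $\mathbb Q$-divisor with $pM$ integral. If $D=K_X+B+M$ is big, then*
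$$\big|\lfloor mD\rfloor-\lfloor B\rfloor\big|$$
*is birational for every multiple $m$ of $p$ with $m\ge p^{c_d}$. In particular $\operatorname{vol}(D)\ge p^{-dc_d}$.*

**Corollary C.** *Let $X$ be a smooth projective $n$-fold.*

1. *If $X$ is of general type, then $|mK_X|$ is birational for all $m\ge2^{c_n}$, and $|\operatorname{Bir}(X)|\le 2^{nc_n}\operatorname{vol}(K_X)$.*
2. *If $\kappa=n-1\geq1$, then $|mK_X|$ defines the Iitaka fibration for $m=12^{c_\kappa}$. If $\kappa=n-2\ge1$, it does so for $m=(12N(22))^{c_\kappa}$.*

The bound on $\operatorname{Bir}(X)$ answers [HMX1, Question 1.2].

The exponent in Theorem B must grow at least exponentially in $d$. Put $s_0=p$ and $s_{i+1}=s_i(s_i+1)$. On $\mathbb P^d$, with coordinate hyperplanes $H_i$, take $B=\sum_{i=0}^d(1-\frac1{s_i+1})H_i$ and $M$ of degree $1/p$. Then $\deg D=1/s_{d+1}<p^{-2^{d+1}}$. So the best exponent lies between $2^{d+1}$ and $c_d=2^{O(d\log d)}$. Similarly, $r_n$ grows at least doubly exponentially [ETW], while Corollary C gives $\log\log r_n=O(n\log n)$.

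**Method.** We use induction on $d$. Sections 3–5 are quantitative versions of known steps: subadjunction as in [HMX2, §4], the method of Angehrn–Siu and Tsuji, and the study of pseudo-effective thresholds on Mori fibre spaces as in [VZ, HMX2]. The new point there is that subadjunction can be carried out within the same set $\Phi_p$.

Sections 6 and 7 replace the usual appeal to bounded families. We bound log canonical thresholds by adjunction to a divisor that computes them. This bounds local Cartier indices, through a comparison of local and global volumes in the style of Fujita and Liu [Liu]. A linear recurrence then produces a section of bounded degree, and this section bounds the volume from below. The idea of playing a threshold bound against a divisor of small degree comes from [Bi, §4].

## 2. Preliminaries

We follow [KM], except that $a(\cdot)$ denotes *log* discrepancy. Fix $p\ge2$, and write $\operatorname{den}(x)$ for the denominator of $x\in\mathbb Q$.

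### 2.1. Coefficients

A rational number $b\in[0,1]$ lies in $\Phi_p$ if and only if $(1-b)\operatorname{den}(pb)\le1$.

Let $B=\sum b_EE$ have coefficients in $\Phi_p$, and put $u_E=\operatorname{den}(pb_E)$. Call a $\mathbb Q$-divisor $N$ *adapted* to $B$ if its coefficient along every prime divisor $E$ lies in $\frac1{u_E}\mathbb Z$. Since $1-b_E\le 1/u_E$, an adapted divisor satisfies
$$\{N\}\le\{B\},\qquad\text{and}\qquad \operatorname{coeff}_EN>0\ \Longrightarrow\ \operatorname{coeff}_EN\ge1-b_E. \tag{2.1}$$

### 2.2. Pairs and models

A **$p$-pair** is a triple $(X,B,M)$ as in Theorem B. In particular $D=K_X+B+M$ is big.

A **$p$-model** $(W,P)$ consists of a normal projective variety $W$, a $\mathbb Q$-Cartier $\mathbb Q$-divisor $P$, a projective resolution $\pi:X\to W$, and an equality
$$K_X+C+M=\pi^*P$$
in which

* $M$ is nef and $pM$ is integral;
* $C$ has snc support and coefficients at most $1$;
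* $B=\pi_*C$ has coefficients in $\Phi_p$.

This is a generalised lc pair in the sense of [BZ]. For a prime divisor $F$ over $W$ put $a(F)=a(F,X,C)$. The model is *klt* if $a(F)>0$ for all $F$. If $p\mid k$, then $kP+\operatorname{div}(f)$ is adapted to $B$ for every nonzero rational function $f$.

We freely replace $X$ by a higher model, and move $K_X$ and $pM$ in their linear equivalence classes. We always arrange that $\operatorname{Supp}C\cup\operatorname{Exc}\pi$ is snc, and that $-F_0$ is $\pi$-ample for some effective exceptional divisor $F_0$.

If $P$ is big, the *associated $p$-pair* on $X$ has as boundary the strict transform of $B$ plus the reduced exceptional divisor. Its divisor $D$ is $\pi^*P$ plus an effective exceptional divisor.

**Lemma 2.1.** *Let $(X,B,M)$ be a $p$-pair, and write $D\sim_{\mathbb Q}A+R$ with $A$ ample and $R\ge0$. Suppose that $\lfloor B\rfloor=0$, or that $\operatorname{Supp}R\subset\operatorname{Supp}\{B\}$. Then $D$ has a $\mathbb Q$-factorial minimal model $(W',P')$ and an ample model $(W,P)$. Both are $p$-models, $P'$ is the pullback of $P$, and their common log discrepancies satisfy $a(F)\ge a(F,X,B)$.*

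*Proof.* For rational $0<s'\ll s\ll1$ we have
$$(1+s)D\sim_{\mathbb Q}K_X+(B+sR-s'\lfloor B\rfloor)+(M+sA+s'\lfloor B\rfloor).$$
The first bracket is a klt boundary and the second is ample. So the models exist by [BCHM], with $P'$ and $P$ the pushforwards of $D$. On a common resolution the pullback of $P$ is at most that of $D$, which gives the inequality. ∎

### 2.3. Potential birationality

A big $\mathbb Q$-Cartier divisor $N$ is *potentially birational* [HMX1, §2.3] if the following holds. For any two very general points $x,y$, possibly after switching them, there is an effective $\Gamma\sim_{\mathbb Q}\lambda N$ with $0<\lambda<1$ which is not klt at $y$, is lc at $x$, and has $\{x\}$ as an lc centre. In that case $|K+\lceil N\rceil|$ is birational [HMX1, Lemma 2.3.4].

The property is preserved by $\mathbb Q$-linear equivalence and by adding an effective $\mathbb Q$-Cartier divisor. If $\pi$ is a birational morphism and $E\ge0$ is exceptional, then it holds for $N$ if and only if it holds for $\pi^*N+E$.

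**Lemma 2.2.** *Let $(X,B,M)$ be a $p$-pair of dimension $d$ with $\lambda D$ potentially birational, and let $k>\lambda+1$ be an integer. Then $|\lceil kD-B\rceil|$ is birational. If $p\mid k$, then $|\lfloor kD\rfloor-\lfloor B\rfloor|$ is birational, so that $\operatorname{vol}(D)\ge k^{-d}$ and $D-\frac1k\lfloor B\rfloor$ is big.*

*Proof.* The divisor $N=(k-1)D+M$ is $\lambda D$ plus a big divisor, and $K_X+\lceil N\rceil=\lceil kD-B\rceil$. If $p\mid k$, then $\lceil kD-B\rceil\le\lfloor kD\rfloor-\lfloor B\rfloor$ by (2.1). ∎

### 2.4. The induction

Put $q_d=p^{c_d}$, so that $q_1=p^{24}$ and $q_d=q_{d-1}^{8d^3}$. We shall prove:

> **(H$_d$)** For every $p$-pair of dimension $d$, the divisor $\frac12q_dD$ is potentially birational.

*Proof of (H$_1$).* Let $b_i$ be the coefficients of $B$. Put $u_i=\operatorname{den}(pb_i)$ and $a_i=1-b_i\le1/u_i$. If three of the $u_i$ are at least $4$, then $\deg D\ge\frac14$.

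Otherwise all but at most two of the $u_i$ divide $6$. Allowing dummy terms with $a_i=0$ and $u_i=1$, we can write
$$\deg D=l/n_0-a_1-a_2,\qquad n_0=6p,\quad l\in\mathbb Z_{>0},\quad u_1\le u_2 .$$
If $u_1\ge4n_0$, then $\deg D\ge1/(2n_0)$. If not, put $n_1=n_0u_1<4n_0^2$, so that $l/n_0-a_1\ge1/n_1$. If $u_2\ge2n_1$, then $\deg D\ge1/(2n_1)$. If $u_2<2n_1$, then $\deg D\ge1/(n_1u_2)\ge 1/(2n_1^2)$.

In all cases $\deg D\ge1/(32n_0^4)\ge p^{-20}$. Hence $\deg(\frac12q_1D)>2$, which proves (H$_1$). ∎

**From now on $d\ge2$, we assume (H$_n$) for all $n<d$, and we write $q=q_{d-1}$.** Note that $p\mid q$ and $q\ge(15d)^d$. By Lemma 2.2, every $p$-pair of dimension $n$ with $1\le n<d$ satisfies
$$qD\text{ is potentially birational},\qquad \operatorname{vol}(D)\ge q^{-n},\qquad D-\tfrac1q\lfloor B\rfloor\text{ is big}. \tag{2.2}$$

## 3. Adjunction with coefficients in $\Phi_p$

Let $(Z,\Delta)$ be a sub-pair, and let $V$ be an lc centre near whose generic point $\Delta$ is effective. Write $V^\nu$ for the normalisation of $V$. For a prime divisor $Q$ over $V$ put
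$$\alpha(Q;Z,\Delta)=\inf_{T,R}\frac{a(R,T,\Delta_T)}{e(R/Q)} .$$
Here $T$ runs over the lc places with centre $V$. Each is realised on a log resolution $(Y,\Delta_Y)$ crepant to $(Z,\Delta)$, and $\Delta_T=(\Delta_Y-T)|_T$. The prime divisor $R$ over $T$ runs over those with $\operatorname{ord}_R|_{\mathbb C(V)}=e(R/Q)\operatorname{ord}_Q$ for a positive integer $e(R/Q)$.

Thus $1-\alpha(Q)$ is the coefficient of the discriminant b-divisor of [FH, Definition 1.3]. It is unchanged by crepant birational modifications that are isomorphisms at the generic point of $V$. We use three facts.

**(A1)** [FH, Theorem 1.2]. If $\Delta\ge0$, then $\alpha(Q)\le1$ for every prime divisor $Q$ on $V^\nu$. If moreover $Z$ is projective, then
$$(K_Z+\Delta)|_{V^\nu}\sim_{\mathbb Q}K_{V^\nu}+\sum_Q(1-\alpha(Q))Q+J,$$
where $J$ is the pushforward of a nef $\mathbb Q$-divisor from a birational model of $V^\nu$.

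**(A2)** Adding to $\Delta$ a $\mathbb Q$-Cartier divisor $G$ whose support does not contain $V$ subtracts $\operatorname{ord}_Q(G|_V)$ from $\alpha(Q)$. This is immediate from the definition.

**(A3)** Let $h:Z_1\to Z$ be dominant and generically finite, and let $\Delta_1$ be the crepant pullback of $\Delta$. Suppose that $V_1\subset Z_1$ dominates $V$ and that $h$ is étale at the generic point of $V_1$. If $Q_1$ is a prime divisor over $V_1$ with $\operatorname{ord}_{Q_1}|_{\mathbb C(V)}=e\operatorname{ord}_Q$, then
$$\alpha(Q_1;Z_1,\Delta_1)\ge e\,\alpha(Q;Z,\Delta).$$

To see (A3), note that an lc place $T_1$ with centre $V_1$ lies over an lc place $T$ with centre $V$. The induced generically finite map $(T_1,\Delta_{T_1})\dashrightarrow(T,\Delta_T)$ is crepant. If $R_1$ lies over $R$ with ramification index $e'$, then $a(R_1)=e'a(R)$ by the proof of [KM, Proposition 5.20]. Also $e(R_1/Q_1)\,e=e'\,e(R/Q)$. The inequality follows.

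**Lemma 3.1.** *Let $(W,P)$ be a $p$-model and $\Gamma\ge0$ a $\mathbb Q$-Cartier divisor on $W$. Let $V\subset W$ be a subvariety over whose generic point $\pi$ is an isomorphism, and whose strict transform is an lc centre of $(X,C+\pi^*\Gamma)$. For prime divisors $Q$ on $V^\nu$ put $\alpha(Q)=\alpha(Q;X,C+\pi^*\Gamma)$, and let $\Theta=\sum(1-\alpha(Q))Q$.*

1. *We have $(P+\Gamma)|_{V^\nu}\sim_{\mathbb Q}K_{V^\nu}+\Theta+M_{V^\nu}+J$. Here $M_{V^\nu}$ is the pushforward of the restriction of $M$, and $J$ is as in (A1).*
2. *Let $N$ be a $\mathbb Q$-Cartier divisor adapted to $B$ whose support does not contain $V$. Then $\alpha(Q)\le1/\operatorname{den}(\operatorname{ord}_Q(N|_V))$ for every prime divisor $Q$ on $V^\nu$.*

*Proof.* Choose $H$ ample on $W$ with $\pi^*H-F_0$ ample. For rational $\eta>0$ choose a general effective $A_\eta\sim_{\mathbb Q}M+\eta(\pi^*H-F_0)$. Then $\Delta_X=C+\pi^*\Gamma+\eta F_0+A_\eta$ satisfies
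$$K_X+\Delta_X\sim_{\mathbb Q}\pi^*(P+\Gamma+\eta H).$$
So $(X,\Delta_X)$ is crepant to a pair $(W,\Delta)$ with $\Delta\ge B$. Statement (1) follows from (A1) for $(W,\Delta)$, together with (A2).

For (2), fix $Q$ and choose $A_\eta$ not containing the centre of $Q$ on $X$. By (A2), $\alpha(Q;W,\Delta)\to\alpha(Q)$ as $\eta\to0$.

On a neighbourhood $U$ of the image of the generic point of $Q$, write $rN=\operatorname{div}(g)$. Let $h:U_1\to U$ be the normalisation of $U$ in the field $\mathbb C(W)(g^{1/r})$. The ramification index of $h$ along a prime divisor $E$ is $u=\operatorname{den}(\operatorname{coeff}_EN)$, which divides $u_E$. The crepant pullback $\Delta_1$ therefore has coefficient at least $1-u(1-b_E)\ge0$ over $E$. So $\Delta_1$ is effective. Also, $h$ is étale over the generic point of $V$, because $g$ is a unit there.

Let $V_1\subset U_1$ lie over $V$, and let $Q_1\subset V_1^\nu$ lie over $Q$ with ramification index $e$. The function $g|_V$ is an $r$-th power in $\mathbb C(V_1)$, so $e\operatorname{ord}_Q(N|_V)\in\mathbb Z$. By (A3) and (A1), $e\,\alpha(Q;W,\Delta)\le1$. Now let $\eta\to0$. ∎

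**Lemma 3.2.** *Let $(W,P)$ be a $p$-model, $E$ a component of $\lfloor B\rfloor$, and $\tilde E\subset X$ its strict transform. Then $(E^\nu,P|_{E^\nu})$ is a $p$-model, with resolution $\tilde E$ and data $(C-\tilde E)|_{\tilde E}$ and $M|_{\tilde E}$.*

*Moreover, let $S$ be an effective $\mathbb Q$-Cartier integral divisor on $W$ not containing $E$. Then every component $Q$ of $S|_{E^\nu}$ has log discrepancy $a(Q)\le\operatorname{ord}_Q(S|_{E^\nu})$ on this model.*

*Proof.* Choose representatives so that neither $K_X+\tilde E$ nor $M$ contains $\tilde E$. By adjunction,
$$K_{\tilde E}+(C-\tilde E)|_{\tilde E}+M|_{\tilde E}=\pi^*P|_{\tilde E}.$$
For a prime divisor $Q$ on $E^\nu$ we get $a(Q)\ge0$ and $\operatorname{den}(p\,a(Q))=\operatorname{den}(\operatorname{ord}_Q(pP|_E))$. With $V=E$ and $\Gamma=0$ we have $\alpha(Q)=a(Q)$. Apply Lemma 3.1(2) with $N=pP$ for the first assertion, and with $N=S$ for the second. ∎

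## 4. From volume to birationality

**Proposition 4.1.** *Let $(W,P)$ be a $p$-model of dimension $d$ with $P$ ample. There is a countable union $\mathcal Z\supset\operatorname{Sing}W$ of proper closed subsets of $W$ with the following property. If $0\le\Gamma\equiv\lambda P$, and $V\not\subset\mathcal Z$ is an lc centre of $(W,\Gamma)$ of dimension $n\ge1$, then*
$$((1+\lambda)P)^n\cdot V\ge q^{-n}.$$

The condition that $V$ is an lc centre is imposed only at its generic point, where $W$ is smooth.

*Proof.* Include $\pi(\operatorname{Supp}C\cup\operatorname{Exc}\pi)$ in $\mathcal Z$. After enlarging $\mathcal Z$, every proper subvariety $V\not\subset\mathcal Z$ admits the following data:

* a smooth variety $Y$ and a dominant generically finite morphism $h:Y\to X$;
* a smooth projective morphism $Y\to T$ over which the crepant pullback $C_Y$ of $C$ has snc support;
* a fibre $V'$ of $Y\to T$ mapping birationally onto $V$, with $h$ étale at its generic point.

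This is the usual covering family argument. The subvarieties of $X$ form countably many families, and we add to $\mathcal Z$ the loci swept out by the non-covering ones. By Noetherian induction on the bases, it suffices to treat the general member of a covering family $\mathcal V\to T_0$. Put $r=\dim\mathcal V-d$. For a general linear projection $T_0\dashrightarrow\mathbb P^r$, the map $\mathcal V\dashrightarrow X\times\mathbb P^r$ is generically finite. Take a log resolution of $\mathcal V$, of the ramification locus of this map, and of the preimage of $C$. Shrink $T_0$ so that everything is log smooth over it. The fibres over $\mathbb P^r$ then give the required families $Y\to T$.

The sub-pair $(Y,C_Y)$ is sub-lc, so $\Lambda=C_Y|_{V'}$ has snc support and coefficients at most $1$. The normal bundle of $V'$ is trivial. Choosing representatives that do not contain $V$, we get
$$K_{V'}+\Lambda+M|_{V'}=P|_{V'}. \tag{4.1}$$

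Let $Q$ be a prime divisor on $V^\nu$. Put $a_Q=1-\operatorname{coeff}_Q\Lambda\ge0$ and $e_Q=\operatorname{den}(pa_Q)$. Apply (A3), then (A2), then (A1) for the effective pair $(Y,h^*\pi^*\Gamma)$. In the notation of Lemma 3.1, this gives
$$\alpha(Q)\le\alpha(Q;Y,C_Y+h^*\pi^*\Gamma)\le a_Q .$$
By (4.1) and Lemma 3.1(2) with $N=pP$, we also have $\alpha(Q)\le1/e_Q$. Hence the number $b_Q=1-\min\{a_Q,1/e_Q\}$ satisfies
$$b_Q\in\Phi_p,\qquad \operatorname{coeff}_Q\Lambda\le b_Q\le\operatorname{coeff}_Q\Theta,$$
and it vanishes unless $Q\subset\operatorname{Supp}\Lambda$.

Replace $(V',\Lambda)$ by a crepant log resolution on which $\Lambda$ and the exceptional locus over $V^\nu$ together have snc support. Let $B^*$ be $\sum b_QQ$ plus the reduced exceptional divisor. Then $B^*\ge\Lambda$, so $D^*=K_{V'}+B^*+M|_{V'}$ is big by (4.1). Thus $\operatorname{vol}(D^*)\ge q^{-n}$ by (2.2).

On the other hand, volume does not decrease when we add a nef or effective divisor, or when we push forward. So Lemma 3.1(1) gives $\operatorname{vol}(D^*)\le((1+\lambda)P)^n\cdot V$. ∎

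We use the Angehrn–Siu cutting lemma in the following form ([AS], [Ko, §6], [HMX1, §2.3]).

> Let $H$ be an ample $\mathbb Q$-divisor on a normal projective variety, and let $x\ne y$ be smooth points. Let $0\le\Gamma\sim_{\mathbb Q}\lambda H$ be lc at $x$ and not klt at either point. Let $V$ be its minimal lc centre at $x$, of dimension $n>0$, and suppose $(\mu H)^n\cdot V>(2n)^n$. Then, possibly after switching $x$ and $y$, there is $\Gamma'\sim_{\mathbb Q}\lambda'H$ with the same properties, with $\lambda'\le\lambda+\mu$, and with minimal lc centre at $x$ of dimension less than $n$.

**Corollary 4.2.** *Let $(W,P)$ be a $p$-model of dimension $d$ with $P$ ample. If $\gamma$ is a positive integer with $(\gamma P)^d\ge1$, then $\gamma q^dP$ is potentially birational.*

*Proof.* Put $H=\gamma P$, and take distinct points $x,y\notin\mathcal Z$. Since $(3dH)^d>2d^d$, some effective divisor $\mathbb Q$-linearly equivalent to $3dH$ has multiplicity at least $d$ at both points. Scaling it down gives a divisor $\Gamma$ as in the cutting lemma, with $\lambda\le3d$.

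At each stage Proposition 4.1 gives $((1+\lambda)H)^n\cdot V\ge q^{-n}$. So we may take $\mu=2dq(1+\lambda)$, and then $1+\lambda'\le3dq(1+\lambda)$. After at most $d-1$ steps the centre is a point, and $\lambda<4d(3dq)^{d-1}\le q^d$. ∎

## 5. Moving the coefficients away from 1

**Proposition 5.1.** *Let $(X,\Delta+S,M)$ be a $p$-pair of dimension $d$, with $S$ prime and $\lfloor\Delta\rfloor=0$. Put $\delta=1/(4q^{d+2})$. Then $D-\delta S$ is pseudo-effective.*

*Proof.* Suppose not. By [BCHM] and [BZ, Lemma 4.4], an MMP for $D-\delta S$ ends with a $\mathbb Q$-factorial Mori fibre space $W\to Z$. Keep the names $\Delta$ and $S$ for the pushforwards to $W$, and let $P$ be the pushforward of $D$. The generalised pair $(W,\Delta+(1-\delta)S+M_W)$ is klt, and $P-\delta S$ is anti-ample over $Z$.

**Step 1: $Z$ is a point.** Suppose not. Take a common log resolution of $X$ and $W$, with boundary the strict transform of $\Delta+S$ plus the reduced exceptional divisor over $X$. Its general fibre over $Z$ is a $p$-pair of dimension between $1$ and $d-1$. By (2.2) and pushing forward, $P-\frac1qS$ is big on the general fibre of $W\to Z$. This is impossible, since $\delta<1/q$.

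So $W$ has Picard number one, $P$ is ample, and $S\ne0$ on $W$.

**Step 2: $(W,\Delta+S+M_W)$ is generalised lc.** Suppose not. Let $t\in(1-\delta,1)$ be the largest number such that $(W,\Delta+tS+M_W)$ is generalised lc. Let $Y_0\to W$ be a $\mathbb Q$-factorial generalised dlt modification of this pair [Bi, 2.13]. All its exceptional divisors have coefficient $1$. The strict transform $S_0$ of $S$ has coefficient $t<1$, so it contains no lc centre. Hence the pair on $Y_0$ stays lc when $t$ is raised to some rational $t'>t$.

Lowering $t$ slightly on $W$ gives a generalised klt pair whose crepant boundary on $Y_0$ is effective. The sum of $M$ and the pullback of an ample divisor on $W$ is nef and big, so it can be absorbed into a klt boundary. We obtain a klt pair $(Y_0,\Xi)$ with $K_{Y_0}+\Xi\sim_{\mathbb Q,W}0$. By [BCHM], applied to $\Xi+\eta S_0$ for small $\eta>0$, the divisor $S_0$ has an ample model $Y$ over $W$.

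Let $E_Y$ be the reduced exceptional divisor of $Y\to W$, and put
$$P_s=K_Y+\Delta_Y+E_Y+sS_Y+M_Y.$$
Then $P_t$ is a pullback from $W$, and $S_Y$ is $\mathbb Q$-Cartier and ample over $W$. The variety $Y$ is also the ample model over $W$ of the lc pair on $Y_0$ with coefficient $t'$. So the generalised pair on $Y$ is lc for $0\le s\le t'$. In particular $(Y,P_0)$ is a $p$-model, and $Y\to W$ is not an isomorphism. Since $W$ is $\mathbb Q$-factorial, $E_Y$ has a component $E$.

Apply Lemma 3.2 to $(Y,P_0)$ and $E$, using a resolution that also resolves $S_Y$. We get
$$P_s|_{\tilde E}=K_{\tilde E}+C_s+M|_{\tilde E},\qquad C_s=C_0+sS_Y|_{\tilde E},$$
and the coefficients of $C_{t'}$ are at most $1$. If $Q$ is a component of $S_Y|_{E^\nu}$, the second part of Lemma 3.2 gives
$$\operatorname{coeff}_QC_t\ge1-a(Q)+t\,a(Q)\ge t>1-\tfrac1q. \tag{5.1}$$

Form $B^*$ from $C_0$ by raising to $1$ the coefficients of all components of $S_Y|_{\tilde E}$ and of all divisors exceptional over $E^\nu$. Then $B^*\ge C_{t'}$, and $B^*$ has coefficients in $\Phi_p$.

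Let $F$ be a component of a general fibre of $E^\nu$ over its image in $W$, and let $\tilde F\subset\tilde E$ be its preimage. Then $1\le\dim F<d$, and $P_{t'}|_F$ is ample. So $(\tilde F,B^*|_{\tilde F},M|_{\tilde F})$ is a $p$-pair. By (2.2), the divisor
$$\big(K_{\tilde E}+B^*-\tfrac1q\lfloor B^*\rfloor+M|_{\tilde E}\big)\big|_{\tilde F}$$
is big. By (5.1), its pushforward to $F$ is at most $P_t|_F\sim_{\mathbb Q}0$. This is a contradiction.

**Step 3: conclusion.** Now $(W,P)$ is a $p$-model with boundary $\Delta+S$. Let $\pi:X'\to W$ be its resolution and $\tilde S$ the strict transform of $S$. By Lemma 3.2 and (2.2), the divisor $q\pi^*P|_{\tilde S}$ is potentially birational. Hence
$$h^0(\tilde S,K_{\tilde S}+\lceil q\pi^*P|_{\tilde S}\rceil)\ge2.$$
The fractional part of $q\pi^*P$ is supported on $\operatorname{Supp}(C-\tilde S)$, so rounding commutes with restriction to $\tilde S$. Kawamata–Viehweg vanishing gives $H^1(X',K_{X'}+\lceil q\pi^*P\rceil)=0$. Therefore
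$$h^0(X',K_{X'}+\tilde S+\lceil q\pi^*P\rceil)\ge2 .$$

By (2.1), the pushforward of this divisor is at most $K_W+S+\Delta+qP=(q+1)P-M_W$. Since $W$ has Picard number one, through a very general point of $W$ there passes a prime divisor $\Gamma\equiv\lambda P$ with $0<\lambda\le q+1$. Proposition 4.1 with $V=\Gamma$ gives
$$(q+2)^dP^d\ge(1+\lambda)^{d-1}\lambda P^d\ge q^{1-d}.$$
Thus $(2q^2P)^d\ge1$, and $2q^{d+2}P$ is potentially birational by Corollary 4.2. Apply Lemma 2.2 to the associated $p$-pair with $k=4q^{d+2}$. It shows that $P-\delta S$ is big. But $P-\delta S$ is anti-ample, a contradiction. ∎

Put $\epsilon=q^{-(d+3)}$. Then $\epsilon<\delta$ and $1-\epsilon\in\Phi_p$.

**Corollary 5.2.** *For every $p$-pair $(X,B,M)$ of dimension $d$, there is a $p$-pair $(X,B^-,M)$ with $B^-\le B$ and all coefficients of $B^-$ at most $1-\epsilon$.*

*Proof.* Bigness is an open condition, so we may first replace each coefficient $1$ by $1-1/u$ with $u\gg0$. Now take a component with coefficient greater than $1-\epsilon$. Raise its coefficient to $1$, and then lower it to $1-\epsilon$. The divisor stays big by Proposition 5.1, since $\epsilon<\delta$. Repeat this for each such component. ∎

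## 6. An explicit bound for log canonical thresholds

In this section $(W,P)$ is a $p$-model of dimension $d$ such that $P$ is ample and $a(F)\ge\epsilon$ for all $F$.

**Proposition 6.1.** *Let $k$ be a positive multiple of $p$, and suppose that $G=kP+\operatorname{div}(f)$ is effective. Then for every prime divisor $F$ over $W$,*
$$\operatorname{ord}_FG\le\epsilon^{-1}q^{d-1}(2k+1)^dP^d\cdot a(F).$$

*Proof.* Choose $\pi:X\to W$ so that it also resolves $G$. Let $\Sigma=\operatorname{Supp}\pi^*G\cup\operatorname{Exc}\pi$. Let $c$ be the minimum of $a(E)/\operatorname{ord}_EG$ over the components $E$ of $\pi^*G$. Then $(X,C+c\pi^*G)$ is sub-lc, so $\operatorname{ord}_FG\le a(F)/c$ for all $F$. Since $a(E)\ge\epsilon$, it suffices to find a component $E$ that attains the minimum and satisfies
$$\operatorname{ord}_EG\le q^{d-1}(2k+1)^dP^d. \tag{6.1}$$

Consider the divisors $Z$ supported on $\Sigma$ for which $\pi^*P+Z$ is ample. They form an open set, which contains $-\eta F_0$ for all small $\eta>0$. Choose a small rational $Z$ in this set such that the numbers
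$$\frac{a(E)-\operatorname{coeff}_EZ}{\operatorname{ord}_EG},\qquad E\subset\operatorname{Supp}\pi^*G,$$
are distinct. Let $c'>0$ be the least of them, attained at $E$. Since $Z$ is small, $E$ also attains $c$. The divisor $C'=C+Z+c'\pi^*G$ has coefficient $1$ along $E$ and coefficients less than $1$ elsewhere. Moreover
$$A=K_X+C'+M=\pi^*P+Z+c'\pi^*G$$
is ample.

Define $B_1$ to have coefficient $1$ along $E$, coefficient $1-1/u$ along the other components of $\Sigma$, and the same coefficients as $C$ elsewhere. Take $u$ so large that $B_1\ge C'$. Then
$$D_1=K_X+B_1+M=A+R,$$
where $R\ge0$ is supported on the components of $\Sigma$ other than $E$. So $(X,B_1,M)$ is a $p$-pair, and it has an ample model $(W_1,P_1)$ by Lemma 2.1.

For sufficiently divisible $l$, the system $|lD_1|$ contains $|lA|+lR$. Hence $E$ is not contracted by $X\dashrightarrow W_1$. It has coefficient $1$ on $W_1$, so Lemma 3.2 and (2.2) give
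$$P_1^{d-1}\cdot E\ge q^{1-d}.$$

Pull back $P_1$ and $G$ to a common resolution. There both are nef, $G$ is effective, and $P_1$ is at most the pullback of $D_1$. Therefore
$$q^{1-d}\operatorname{ord}_EG\le P_1^{d-1}\cdot G\le(P_1+G)^d\le\operatorname{vol}(D_1+\pi^*G).$$
Finally, $G$ is adapted to $B$, so (2.1) gives $\pi_*B_1\le B+G$. Hence $\pi_*(D_1+\pi^*G)\le P+2G$, and the last volume is at most $(2k+1)^dP^d$. This proves (6.1). ∎

Next we pass to arbitrary effective $\mathbb Q$-divisors. Put $\tau=15^dq^{d^2+d+2}$.

**Corollary 6.2.** *Let $\gamma$ be a positive integer such that $L=\gamma P$ satisfies $1\le L^d\le2^d$. Then $\operatorname{ord}_FG\le\tau\,a(F)$ for every effective $G\sim_{\mathbb Q}L$ and every prime divisor $F$ over $W$.*

*Proof.* We may assume that $F$ lies on $X$. Put $k=3\gamma q^d$ and
$$N=\pi^*((k-1)P-q^dG)+M\ \sim_{\mathbb Q}\ q^d\pi^*L+\big((\gamma q^d-1)\pi^*P+M\big).$$
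The last bracket is big, so $N$ is potentially birational by Corollary 4.2. Hence the divisor
$$K_X+\lceil N\rceil=\lceil\pi^*(kP-q^dG)-C\rceil$$
has a nonzero section $f$. Put $G'=kP+\operatorname{div}(f)$. For every prime divisor $E$ on $X$ we then have
$$\operatorname{ord}_EG'>q^d\operatorname{ord}_EG-a(E). \tag{6.2}$$

If $E$ lies on $W$, this gives $\operatorname{coeff}_E(-G')<1-b_E$. Since $-G'$ is adapted to $B$, (2.1) shows that $G'\ge0$. By Proposition 6.1,
$$\operatorname{ord}_FG'\le q^{2d+2}(7\gamma q^d)^dP^d\,a(F)\le14^dq^{d^2+2d+2}a(F).$$
Combining this with (6.2) for $E=F$ proves the claim. ∎

## 7. Local indices and nonvanishing

For a closed point $x$ of a $d$-dimensional klt pair $(W,\Delta)$, the normalised volume is
$$\widehat{\operatorname{vol}}(x,W,\Delta)=\inf_F\ a(F,W,\Delta)^d\operatorname{vol}(\operatorname{ord}_F).$$
It suffices to let $F$ run over the prime divisors over $W$ with centre $x$ [LiX]. Here
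$$\operatorname{vol}(\operatorname{ord}_F)=\lim_{l\to\infty}\frac{d!}{l^d}\dim\mathcal O_{W,x}/\{g:\operatorname{ord}_Fg\ge l\}.$$
We use two theorems.

* For every $d$-dimensional klt singularity, $\widehat{\operatorname{vol}}(x,W,0)\le d^d$ [LiuX, Theorem 1.6].
* Under a finite Galois crepant morphism of klt germs of degree $r$, the normalised volume of the source is $r$ times that of the target [XZ, Theorem 1.3].

**Lemma 7.1.** *Let $(W,P)$ be a $\mathbb Q$-factorial klt $p$-model of dimension $d$. Let $L$ be a nef $\mathbb Q$-divisor with $L^d\ge1$. Suppose that $\operatorname{ord}_FG\le\tau a(F)$ for all $F$ and all effective $G\sim_{\mathbb Q}L$. Then near each closed point, $rpP$ is Cartier for some integer $1\le r\le(d\tau)^d$.*

*Proof.* Put $\Delta_0=\sum(1-1/u_E)E\le B$. The negativity lemma gives $M\le\pi^*\pi_*M$, so $a(F,W,\Delta_0)\ge a(F)>0$ for all $F$.

Let $F$ have centre $x$. If $s>0$ and $s^d\operatorname{vol}(\operatorname{ord}_F)<L^d$, then counting sections gives an effective $G\sim_{\mathbb Q}L$ with $\operatorname{ord}_FG\ge s$. Hence $(\tau a(F))^d\operatorname{vol}(\operatorname{ord}_F)\ge1$. It follows that
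$$\widehat{\operatorname{vol}}(x,W,\Delta_0)\ge\tau^{-d}.$$

Let $r$ be the least positive integer such that $rpP=\operatorname{div}(g)$ near $x$ for some $g$. Form the normal cyclic cover of degree $r$,
$$\tilde W=\operatorname{Spec}\bigoplus_{j=0}^{r-1}\mathcal O_W(\lfloor jpP\rfloor)\,g^{j/r}.$$
By minimality of $r$, the $r$-th power of a homogeneous element of degree $j\neq0$ lies in $\mathfrak m_x$. So there is a single point $\tilde x$ over $x$. The ramification index along $E$ is $u_E$, so $(\tilde W,0)\to(W,\Delta_0)$ is crepant. The two theorems above give $r\tau^{-d}\le\widehat{\operatorname{vol}}(\tilde x,\tilde W,0)\le d^d$. ∎

The least common multiple of these local indices could be exponentially large. The next lemma avoids that loss.

**Lemma 7.2.** *Let $W$ be a normal projective variety of dimension $d$, let $N$ be a $\mathbb Q$-divisor, and let $I$ be a positive integer. Suppose that near each point $iN$ is Cartier for some $1\le i\le I$. Then the sequence $\chi(\mathcal O_W(\lfloor jN\rfloor))$, $j\in\mathbb Z$, satisfies a monic linear recurrence of order at most $(d+1)I^2$.*

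*Proof.* Let $\mathcal A=\bigoplus_{j\in\mathbb Z}\mathcal O_W(\lfloor jN\rfloor)$. Consider graded $\mathcal A$-modules $\mathcal F$ with coherent graded pieces. Put $\chi_{\mathcal F}(j)=\chi(\mathcal F_j)$, and let $\sigma$ be the shift operator on sequences.

Wherever $iN$ is Cartier, multiplication gives an isomorphism $\mathcal A_i\otimes\mathcal F\cong\mathcal F(i)$. Taking $i=I!$ shows that $\operatorname{Supp}\mathcal F$ is closed. It also shows that $\chi_{\mathcal F}$ is a polynomial of degree at most $d$ on each residue class modulo $I!$. So $(\sigma^{I!}-1)^{d+1}$ annihilates $\chi_{\mathcal F}$.

We claim that $\chi_{\mathcal F}$ is also annihilated by a product of operators $\sigma^i-1$ with $1\le i\le I$. We use Noetherian induction on $\operatorname{Supp}\mathcal F$, the case $\mathcal F=0$ being trivial. Choose an affine open $\iota:U\hookrightarrow W$ that meets the support and on which $iN$ is principal for some $i\le I$. This gives an isomorphism $\phi:\mathcal F|_U\to\mathcal F(i)|_U$. Let $\mathcal G$ be the kernel of
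$$\mathcal F\oplus\mathcal F(i)\to\iota_*(\mathcal F(i)|_U),\qquad(s,t)\mapsto\phi(s|_U)-t|_U .$$
It is a graded module with coherent pieces, and its projections to $\mathcal F$ and $\mathcal F(i)$ are isomorphisms over $U$. So $(\sigma^i-1)\chi_{\mathcal F}$ is a signed sum of the sequences attached to the kernels and cokernels of these projections. These modules have strictly smaller support, and the claim follows.

Hence $\chi_{\mathcal A}$ is annihilated by the greatest common divisor of the two polynomials in $\sigma$. Its roots are roots of unity of order at most $I$, of which there are at most $I^2$. Each has multiplicity at most $d+1$. ∎

**Corollary 7.3.** *Let $(W,P)$ be a $\mathbb Q$-factorial klt $p$-model of dimension $d$ with $P$ nef and big. Suppose that near each point $rpP$ is Cartier for some $1\le r\le I$. Then $H^0(W,\lfloor jpP\rfloor)\ne0$ for some $1\le j\le(d+1)I^2$.*

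*Proof.* The divisor $M+\frac12\pi^*P$ is nef and big, and $(X,C)$ is sub-klt. So there is an effective $\Delta_1\sim_{\mathbb Q}\pi_*M+\frac12P$ with $(W,B+\Delta_1)$ klt. For $j\ge1$ we have
$$\lfloor jpP\rfloor\sim_{\mathbb Q}K_W+(B-\{jpP\}+\Delta_1)+(jp-\tfrac32)P .$$
The boundary in brackets is effective by (2.1), and it is klt. Kawamata–Viehweg vanishing gives $h^0(\lfloor jpP\rfloor)=\chi(\lfloor jpP\rfloor)$ for all $j\ge1$.

If this number vanished for $1\le j\le(d+1)I^2$, it would vanish for all $j\ge1$ by Lemma 7.2. That is impossible, because $P$ is big. ∎

## 8. Proofs of the main results

**Proof of (H$_d$).** Let $(X,B,M)$ be a $p$-pair of dimension $d$. By Corollary 5.2, we may assume that the coefficients of $B$ are at most $1-\epsilon$. Let $(W',P')$ and $(W,P)$ be the minimal and ample models from Lemma 2.1. Their log discrepancies are at least $\epsilon$.

Let $\gamma$ be the least positive integer with $(\gamma P)^d\ge1$. By Corollary 4.2, $\gamma q^dP$ is potentially birational, and hence so is $\gamma q^dD$. It remains to prove that $2\gamma q^d\le q_d$. This is clear if $\gamma=1$, so assume $\gamma\ge2$. By minimality of $\gamma$, the divisor $L=\gamma P$ satisfies $1\le L^d\le2^d$.

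Put $s=d^2+d+3$, so that $d\tau\le q^s$. By Corollary 6.2, Lemma 7.1 applies to $(W',P')$ and the pullback of $L$. So Corollary 7.3 applies to $(W',P')$ with $I=q^{ds}$. Pushing forward to $W$, we obtain an effective divisor
$$G=jpP+\operatorname{div}(f),\qquad 1\le j\le(d+1)q^{2ds}.$$
It is nonzero because $P$ is ample. Let $E$ be a component of $G$. By (2.1), $\operatorname{ord}_EG\ge a(E)>0$. Now apply Corollary 6.2 to $\frac{\gamma}{jp}G\sim_{\mathbb Q}L$ and $F=E$. This gives
$$\gamma\le\tau jp\le q^{(2d+1)s+2}.$$
Since $d\ge2$, we conclude that
$$2\gamma q^d\le q^{(2d+1)s+d+3}=q^{2d^3+3d^2+8d+6}\le q^{8d^3}=q_d .$$
This completes the induction. ∎

**Proof of Theorem B.** Combine (H$_d$) with Lemma 2.2. ∎

**Proof of Theorem A.** We have $\beta\ge1$, so $p=bN(\beta)\ge2$. We use the Fujino–Mori canonical bundle formula [FM], in the form given for arbitrary $\kappa$ in [VZ, Set-up 1.1 and Lemma 1.2]. It provides a smooth projective model $Y$ of the base of the Iitaka fibration, and $\mathbb Q$-divisors $D_Y$ and $L_Y$, such that:

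* $D_Y$ has snc support and coefficients in $\Phi_p$;
* $L_Y$ is nef and $pL_Y$ is integral;
* $K_Y+D_Y+L_Y$ is big;
* for $b\mid m$, the system $|mK_X|$ defines the Iitaka fibration if and only if $|\lfloor m(K_Y+D_Y+L_Y)\rfloor|$ is birational.

Now apply Theorem B to $(Y,D_Y,L_Y)$, which has dimension $\kappa$. ∎

**Proof of Corollary C.** For the first assertion of (1), apply (H$_n$) and the first part of Lemma 2.2 with $p=2$ and $B=M=0$.

The group $G=\operatorname{Bir}(X)$ is finite, and after changing the smooth model we may assume that it acts regularly on $X$. Then $K_X$ is the pullback of $K_W+B$, where $W=X/G$ and $(W,B)$ is klt with coefficients of the form $1-1/u$. This is a $2$-model with $M=0$. Theorem B for the associated $2$-pair gives
$$\operatorname{vol}(K_X)/|G|=\operatorname{vol}(K_W+B)\ge2^{-nc_n}.$$

For (2), an elliptic curve has $b=1$ and $N(2)=12$. For a surface of Kodaira dimension zero, $b$ divides $12$ and one may take $\beta\le22$ [VZ, Introduction], so $bN(\beta)$ divides $12N(22)$. Now apply Theorem A. ∎
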